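\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lap}{\lessapprox}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Subconformal NLKG below energy norm]{Global existence for subconformal NLKG down to the threshold of the local theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3D$ defocusing Klein-Gordon and wave equations with power $2\le p\le\frac{3+\sqrt5}{2}$ are globally well-posed in $H^s\times H^{s-1}$ for all $s>1-\frac1{p-1}$, and that the $2D$ cubic equations are globally well-posed for all $s>\frac14$. These are the thresholds of the local theory, and no symmetry is assumed. We also lower the known threshold for the remaining $3D$ powers $p<3$. The main tool is a bilinear estimate in which the low-frequency factor is measured only by its energy flux through null planes. It yields long-time bounds for the high frequencies, and these show in turn that the mollified energy and its flux are almost conserved.
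\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of the defocusing equation
\begin{equation}\label{eq}
\partial_{tt}u-\Delta u+\mu u=-F(u),\qquad F(u):=|u|^{p-1}u,
\end{equation}
on $\R^d$, mainly with $d=3$. This is the Klein-Gordon equation if $\mu=1$ and the wave equation if $\mu=0$. We write $u[t]:=(u(t),\partial_tu(t))$ and take data $u[0]$ in $\cH^s:=H^s\times H^{s-1}$. A solution is understood to be continuous in $\cH^s$, to satisfy Duhamel's formula, and to lie in the Strichartz space in which the local solution is constructed.

Two symmetries of the wave equation limit the local theory. Scaling and Lorentz boosts give respectively the exponents
\[
s_c:=\frac d2-\frac2{p-1},\qquad s_l:=\frac{d+1}4-\frac1{p-1}.
\]
The second is the larger one exactly when $p$ is \emph{subconformal}, that is, $p<1+\frac4{d-1}$. We consider two subconformal cases: $d=3$ with $2\le p<3$, and $d=2$ with $p=3$. In both, the Strichartz estimates show that \eqref{eq} is locally well-posed for $s_l<s<1$, with Lipschitz dependence on the data and a lifespan bounded below in terms of $\|u[0]\|_{\cH^s}$; see \cite{L,LS}.\footnote{If $d=3$ the contraction rests on $\|F(u)\|_{L^{2/(1+s)}_tL^{2/(2-s)}_x}\le\|u\|^{p-1}_{L^{2(p-1)}_{t,x}}\|u\|_{L^{2/s}_tL^{2/(1-s)}_x}$.} The same papers show that local well-posedness fails below $s_l$ for the focusing power.

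Solutions with data in $\cH^1$ conserve the energy
\[
E(u(t)):=\int e(u)\,dx,\qquad e(u):=\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+\tfrac\mu2u^2+\tfrac1{p+1}|u|^{p+1},
\]
and are therefore global. If $s<1$ the energy is infinite. The basic question is then whether solutions are still global in the whole range of the local theory.

Using Bourgain's truncation method \cite{Bo}, Kenig, Ponce and Vega \cite{KPV} proved global existence for the $3D$ wave equation when $2\le p<5$ and
\begin{equation}\label{kpv}
s>\frac{26p-3p^2-39}{2(p-1)(7-p)}.
\end{equation}
The Klein-Gordon equation was treated in \cite{MZF}. For $3<p<5$ and $s$ close to $1$, Roy \cite{R1} used the $I$-method \cite{CKSTT} to obtain global existence and scattering for radial Klein-Gordon data, and Kwon and Roy \cite{KR} removed the symmetry. The $3D$ cubic wave equation was studied further in \cite{GP,BC,R2}. For radial data and $3\le p<5$, Dodson \cite{D1,D2,D3} reached the threshold of the local theory for the wave equation. In the subconformal $3D$ case we know of no improvement of \eqref{kpv} for general data. For the $2D$ cubic equation the best result known to us is $s>\frac25$, proved by Roy \cite{R3} on the torus.

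Our main result answers the question, up to the endpoint, for an interval of powers.

\begin{thm}\label{main}
Let $d=3$, $\mu\in\{0,1\}$ and $2\le p<3$. Put $p_*:=\frac{3+\sqrt5}2$ and
\[
s_p:=\begin{cases}s_l=1-\dfrac1{p-1},&2\le p\le p_*,\\[2mm] s_c+\dfrac{1-s_c}{2p+1},&p_*\le p<3.\end{cases}
\]
If $s_p<s<1$ then \eqref{eq} is globally well-posed in $\cH^s$, and
\begin{equation}\label{growth}
\|u[t]\|_{\cH^s}\le C_1\langle t\rangle^{C_2}
\end{equation}
with $C_1=C_1(p,s,\|u[0]\|_{\cH^s})$ and $C_2=C_2(p,s)$.
\end{thm}

\begin{thm}\label{two}
Let $d=2$, $\mu\in\{0,1\}$ and $p=3$. If $s_l=\frac14<s<1$ then \eqref{eq} is globally well-posed in $\cH^s$ and \eqref{growth} holds.
\end{thm}

For instance, the threshold \eqref{kpv} is lowered from $\frac1{10}$ to $0$ for $p=2$, and from $\frac37$ to $\frac14$ for the mass-critical power $p=\frac73$. By finite speed of propagation, global existence on the torus follows for the same exponents.

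\begin{rem}
The theorems do not include the endpoint $s=s_l$, and they make no claim about scattering. For $p_*<p<3$ our threshold is below \eqref{kpv} but above $s_l$.
\end{rem}

We now fix some notation. The letters $K,M,N,\lambda$ denote dyadic numbers $\ge1$, and $D:=\sqrt{-\Delta}$. The multiplier $P_{\le K}$ has symbol $\phi(\xi/K)$, where $\phi$ is smooth, radial, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|\le2$. We put $P_1:=P_{\le1}$, $P_K:=P_{\le K}-P_{\le K/2}$, $P_{>K}:=1-P_{\le K}$, $u_K:=P_Ku$ and $u_{\le K}:=P_{\le K}u$. Frequencies, translations and convolutions always refer to the space variable.

Let $\rho_K(x):=K^d\langle Kx\rangle^{-10}$. If $g$ has frequencies $|\xi|\lesssim K$, then $g$ is reproduced by a Schwartz kernel at scale $1/K$, so that
\begin{equation}\label{lc}
|\nabla^jg(x+y)|\lesssim_jK^j\langle Ky\rangle^{10}\,(|g|*\rho_K)(x).
\end{equation}

A \emph{free wave at frequency $M$} is a function $\psi=e^{-itD}\psi_0$ with $\|\psi_0\|_{L^2}\le1$ and $\widehat{\psi_0}$ supported in $M/2\le|\xi|\le2M$. It obeys the Strichartz estimates \cite{GV}
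\begin{align}
\|\psi\|_{L_t^{2/\sigma}L_x^{2/(1-\sigma)}}&\lesssim_\sigma M^\sigma&&(d=3,\ 0\le\sigma<1),\label{str3}\\
\|\psi\|_{L_t^{3/\sigma}L_x^{6/(3-4\sigma)}}&\lesssim M^\sigma&&(d=2,\ 0\le\sigma\le\tfrac34).\label{str2}
\end{align}

For $\theta\in S^{d-1}$ write $x=x_\perp+(x\cdot\theta)\theta$. Let $\nabla_\theta^\perp$ be the gradient in $x_\perp$ and let $L_\theta:=\partial_t+\theta\cdot\nabla$. Let $P^\theta_\lambda$ be the analogue of $P_\lambda$ in the variable $x_\perp$. Given a time interval $[0,\tau]$ we consider the null planes
\[
\Pi_{\theta,c}:=\{(t,x):\ 0\le t\le\tau,\ x\cdot\theta=t-c\},\qquad c\in\R,
\]
with the measure $dt\,dx_\perp$, and we set
\[
\|g\|_{\Pi_\theta}:=\sup_c\|g\|_{L^2(\Pi_{\theta,c})}.
\]
This norm is translation invariant, so convolution with a finite measure is bounded on it. We write $\|\cdot\|_2$ for the norm of $L^2([0,\tau]\times\R^d)$. The next estimate is proved in Section \ref{secbil}.

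\begin{prop}[``Bilinear estimate'']\label{bil}
Let $d\ge2$ and let $\psi$ be a free wave at frequency $M$. Let $g$ be any function with frequencies $|\xi|\le M/8$. Then
\[
\|g\psi\|_2\lesssim\sum_\lambda\lambda^{\frac{d-1}2}\sup_\theta\|P_\lambda^\theta g\|_{\Pi_\theta}.
\]
\end{prop}

Let us describe the main ideas.

As in the $I$-method, we follow the energy of $v:=P_{\le N}u$, which is initially $O(\cE)$ with $\cE:=N^{2(1-s)}$. The usual procedure cuts time into intervals on which the Strichartz norms of $v$ are controlled, and pays for the number of intervals. We avoid this by following a second quantity, the flux of the energy through null planes. The flux controls $\|\nabla_\theta^\perp v\|_{\Pi_\theta}$. In $3D$, Proposition \ref{bil} then gives $\|v\psi\|_2\lesssim\cE^{1/2}$ up to logarithms, for every free wave $\psi$. This substitutes for an $L^2_tL^\infty_x$ bound on $v$, which we do not have, and it requires no subdivision of time. By H\"older's inequality, the potential $|v|^{p-1}$ is a small perturbation for waves of frequency $\gtrsim N$ as soon as $\cE^{(p-1)/2}\ll N$. This condition is precisely $s>s_l$.

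It remains to control the high frequencies that $F(v)$ generates out of a frequency $K\ll N$. For this frequency we do subdivide time, at the cost of a power of $N/K$. On the other hand $F$ has $p$ derivatives, so a frequency $K$ feeds the frequency $N$ only with the weight $(K/N)^p$. The gain covers the cost when $p(3-p)\ge1$, which is the origin of $p_*$.

Several ingredients have precedents. The plane wave decomposition behind Proposition \ref{bil} is that of Tataru's null frame estimates \cite{Ta}. Bringmann \cite{Br} used the energy flux to control the interaction of a finite-energy solution with the wave packets of a random wave. Long-time Strichartz estimates were combined with the $I$-method by Dodson \cite{D1} for radial waves, and recently by Su and Zhao \cite{SZ} for the cubic Schr\"odinger equation.

\section{Proof of Theorem \ref{main}}\label{secmain}

We deduce Theorem \ref{main} from three propositions, whose proofs follow in later sections. Until the last step we assume that $u[0]\in\cH^1$, so that $u$ is global and $F(u)\in C_tL^2_x$. Implicit constants may depend on $p$, $s$ and $\|u[0]\|_{\cH^s}$, but not on $\|u[0]\|_{\cH^1}$.

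Fix $T\ge1$ and a large $N$. Put
\[
v:=P_{\le N}u,\qquad w:=u-v,\qquad\cE:=N^{2(1-s)}.
\]
Bernstein's inequality and $s>s_c$ give
\begin{equation}\label{init}
E(v(0))\lesssim\cE.
\end{equation}
For $0\le\tau\le T$ let
\[
\cF(\tau):=\sup_{0\le t\le\tau}E(v(t))+\sup_{\theta,c}\int_{\Pi_{\theta,c}}|L_\theta v|^2+|\nabla_\theta^\perp v|^2+|v|^{p+1}.
\]

For $K\ge2$ let $z_K:=u_K+iD^{-1}\partial_tu_K$, so that
\[
(\partial_t+iD)z_K=-iD^{-1}P_K(\mu u+F(u)).
\]
Let $x_K(I)$ be the $V^2(I;L^2)$ norm of $e^{itD}z_K$, that is, its supremum plus its $2$-variation on the interval $I$. We use two standard properties of this norm \cite{HHK}.

First, let $q>2$, let $X$ be a Banach space, and let $B(t)$ be linear maps such that $\|B(t)\psi(t)\|_{L^q(I;X)}\le b$ for all free waves at frequency $K$. Since $V^2\subset U^q$, we have
\begin{equation}\label{trans}
\|B(t)z_K(t)\|_{L^q(I;X)}\lesssim_qb\,x_K(I).
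\end{equation}
Second, Duhamel's formula and duality give
\begin{equation}\label{dual}
x_K(I)\lesssim\|z_K(\inf I)\|_{L^2}+K^{-1}\sup_\psi\Big|\int_I\int(\mu u+F(u))\overline\psi\,dx\,dt\Big|.
\end{equation}
Here $\psi=\sum_ja_j1_{I_j}(t)\psi_j$, where the $I_j$ are disjoint intervals, the $\psi_j$ are free waves at frequency $K$, and $\sum|a_j|^2\le1$. Such a $\psi$ obeys every $L^q_t$ estimate with $q\ge2$ that free waves obey.

Next we introduce the expected size $c_K$ of $u_K$ in $L^2$. With $\eta:=\frac12\min(1-s,s-s_l)$, let $c_K:=\cE^{1/2}/K$ for $K\le N$, and for $K>N$ let
\[
c_K:=K^{-s}\Big[\Big(\frac NK\Big)^\eta+\sum_{K'}\min\Big(\frac K{K'},\frac{K'}K\Big)^\eta\|P_{K'}u[0]\|_{\cH^s}\Big].
\]
Then $c_N=N^{-s}$, $\sum_{K>N}K^{2s}c_K^2\lesssim1$, and
\begin{equation}\label{env}
c_K\lesssim\frac MKc_M\quad(K\le M),\qquad c_K\lesssim\Big(\frac MK\Big)^{s-\eta}c_M\quad(K\ge M).
\end{equation}
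Finally let
\[
\gamma:=\min\Big(\frac2{3-p},2p\Big),\qquad R:=N^{\frac\gamma{\gamma+1}},\qquad
J_K:=\begin{cases}K,&K\le R,\\(N/K)^\gamma,&R\le K\le N,\\1,&K\ge N.\end{cases}
\]
One checks that $1-s_p=\frac\gamma{\gamma+1}(1-s_c)$. Hence, with $\delta:=\min\{(p-1)(s-s_p),\frac12\}$,
\begin{equation}\label{gap}
\cE^{\frac{p-1}2}\le N^{-\delta}R^{\frac{5-p}2}.
\end{equation}

We call an interval $I\subset[0,\tau]$ \emph{$K$-admissible} if either $R<K\le N$ and $|I|\le1/J_K$, or $K>N$ and $I=[0,\tau]$. Our bootstrap hypothesis, with a constant $A\ge1$, is
\begin{equation}\label{H}
\cF(\tau)\le A\cE,\qquad x_K(I)\le Ac_K\quad\text{for all $K>R$ and all $K$-admissible $I$}.
\end{equation}
We write $X\lap Y$ if $X\lesssim_{\epsilon,A}T^CN^\epsilon Y$ for every $\epsilon>0$, where $C$ depends only on $p$ and $s$. We shall use the majorants
\[
u_K^*:=\Big(|u_K|+\frac{|\partial_tu_K|}{K+N}\Big)*\rho_K,\qquad v^*:=\sum_{K\le N}u_K^*,\qquad w^*:=\sum_{K>N}u_K^*.
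\]
By \eqref{lc} we have $|u_K|\lesssim u_K^*$ and $|\partial_tu_K|\lesssim(K+N)u_K^*$.

\begin{prop}[``Weighted bounds'']\label{wb}
Assume \eqref{H}. Then every free wave $\psi$ at a frequency $M\ge2$ satisfies
\begin{equation}\label{kato}
\|v^*\psi\|_2\lap\cE^{1/2},
\end{equation}
and
\begin{equation}\label{plane}
\sup_{\theta,c}\|v^*\|_{L^2_tL^\infty_{x_\perp}(\Pi_{\theta,c})}\lap\cE^{1/2}.
\end{equation}
Moreover, for all $K\ge1$, all intervals $I\subset[0,\tau]$ and all $y\in\R^3$,
\begin{align}
\|v^*u_K^*(\cdot+y)\|_{L^2(I\times\R^3)}&\lap\cE^{1/2}c_K\langle J_K|I|\rangle^{1/2},\label{katoK}\\
\|u_K^*\|_{L_t^{2/\sigma}(I)L_x^{2/(1-\sigma)}}&\lap K^\sigma c_K\langle J_K|I|\rangle^{\sigma/2}.\label{strK}
\end{align}
In \eqref{strK}, $\sigma$ is any fixed number in $[0,1)$, and $\sigma=1$ is allowed if $K\le N$.
\end{prop}

\begin{prop}[``Long-time bound'']\label{lt}
Assume \eqref{H}. If $M>R$ and $I$ is $M$-admissible, then $x_M(I)\lesssim(A^{1/2}+r_1)c_M$ with $r_1\lap N^{-\delta}$.
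\end{prop}

\begin{prop}[``Almost conservation of energy and flux'']\label{acl}
Assume \eqref{H}. Then $\cF(\tau)\lesssim(1+r_2)\cE$ with $r_2\lap N^{-\delta}$.
\end{prop}

The proof of Theorem \ref{main} has three steps.

\begin{itemize}
\item \emph{Continuity argument.} The constants in the symbols $\lesssim$ of Propositions \ref{lt} and \ref{acl} do not depend on $A$. We first choose $A$ large, and then $N\sim C'T^{C''}$ so that $r_1,r_2\le1$. Then \eqref{H} implies the same bounds with $A/2$ in place of $A$. By \eqref{init}, \eqref{H} holds at $\tau=0$. The quantities $\cF(\tau)$ and $\sup_{K,I}x_K(I)/c_K$ are continuous in $\tau$; for the latter, note that $Kx_K([0,T])$ is bounded in $K$ while $Kc_K\to\infty$. Hence \eqref{H} holds with $\tau=T$.

\item \emph{Growth of the norm.} On $[0,T]$ we have $\|v(t)\|_{L^2}\lesssim T\cE^{1/2}$, by integrating $\partial_tv$. Therefore
\[
\|u[t]\|_{\cH^s}\lesssim T\cE^{1/2}+\Big(\sum_{K>N}K^{2s}c_K^2\Big)^{1/2}\lesssim TN^{1-s}.
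\]
By the choice of $N$ and time reversal, this is \eqref{growth} for data in $\cH^1$.

\item \emph{Global existence.} Approximate data in $\cH^s$ by data in $\cH^1$. The approximating solutions obey \eqref{growth} uniformly. On a bounded time interval the local theory can therefore be iterated with a fixed step. It shows that these solutions converge to the solution with the given data, and that the latter obeys \eqref{growth} and depends continuously on the data.
\end{itemize}

\section{Proof of ``Weighted bounds''}\label{secwb}

From \eqref{H} we get
\begin{equation}\label{l2}
\|u_K^*\|_{L^\infty_tL^2_x}\lap c_K\quad(K\ge1),\qquad\|v^*\|_{L^\infty_tL^6_x}\lap\cE^{1/2},\qquad\|v^*\|_{L^\infty_{t,x}}\lap N^2.
\end{equation}
If $\mu=0$, the block $K=1$ costs a factor $T$, as in the second step above.

Let $K\le N$, and let $g$ be a translate of $u_K$ or of $(K+N)^{-1}\partial_tu_K$. The function $u_K$ is obtained from $v$ by a convolution, and $\partial_t=L_\theta-\theta\cdot\nabla$. So for every $\theta$ we can write
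\begin{equation}\label{split}
g=k_1*v+N^{-1}k_2*L_\theta v,
\end{equation}
where the measures $k_1$, $k_2$ and $N^{-1}\nabla k_2$ have bounded mass. It follows from \eqref{H} that
\begin{equation}\label{fluxg}
\|\nabla_\theta^\perp g\|_{\Pi_\theta}\lesssim_A\cE^{1/2}.
\end{equation}
Bernstein's inequality in the direction $\theta$ gives $\|g\|_{\Pi_\theta}\lap K^{1/2}c_K\le\cE^{1/2}$. Consequently
\begin{equation}\label{lam}
\lambda\|P_\lambda^\theta g\|_{\Pi_\theta}\lap\cE^{1/2}\quad\text{for all }\lambda,
\end{equation}
and only $O(\log N)$ values of $\lambda$ contribute.

Since $v^*$ is a sum of $O(\log N)$ averages of such functions $|g|$, it is enough to prove \eqref{kato} and \eqref{plane} with $g$ in place of $v^*$. Estimate \eqref{plane} follows from \eqref{lam} and Bernstein's inequality in $x_\perp\in\R^2$. If $K\le M/16$, then \eqref{kato} follows from \eqref{lam} and Proposition \ref{bil}. If $K>M/16$, then $M\lesssim N$. In that case \eqref{str3} with $\sigma$ close to $1$, together with the inequalities of Bernstein and H\"older, gives $\|\psi\|_{L^2_tL^\infty_x}\lap M$. Hence $\|g\psi\|_2\lap c_KM\lesssim\cE^{1/2}$.

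We turn to \eqref{katoK} and \eqref{strK}. There are two cases.

\begin{itemize}
\item $K\le R$. Here $J_K=K$ and the equation is not needed. By \eqref{l2} and Bernstein's inequality, the left side of \eqref{katoK} is at most
\[
|I|^{1/2}\|v^*\|_{L_t^\infty L_x^6}\|u_K^*\|_{L_t^\infty L_x^3}\lap|I|^{1/2}\cE^{1/2}K^{1/2}c_K.
\]
Likewise the left side of \eqref{strK} is $\lap|I|^{\sigma/2}K^{3\sigma/2}c_K$.

\item $K>R$. We cover $I$ by $O(\langle J_K|I|\rangle)$ $K$-admissible intervals, so we may assume that $I$ is $K$-admissible. We have $u_K^*\lesssim|z_K|*\rho_K$. Thus \eqref{strK} for $\sigma<1$ follows from \eqref{str3}, \eqref{trans} and \eqref{H}. The case $\sigma=1$, $K\le N$ follows from the case of $\sigma$ close to $1$ as above. For \eqref{katoK} let $0<\epsilon<1$. H\"older's inequality and \eqref{kato} give
\[
\|(v^*)^{1-\epsilon}\psi\|_{L_t^{2/(1-\epsilon)}L^2_x}\le\|v^*\psi\|_2^{1-\epsilon}\|\psi\|^\epsilon_{L_t^\infty L_x^2}\lap\cE^{1/2}
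\]
for every free wave at frequency $K$, and hence for its translates. The time exponent exceeds $2$, so \eqref{trans} transfers this bound to the translates of $z_K$. Since $(v^*)^\epsilon\lap N^{2\epsilon}$ and $\epsilon$ is arbitrary, we obtain \eqref{katoK}.
\end{itemize}

\section{Proof of ``Long-time bound''}

We begin with two lemmas. The first expresses the smoothness of $F$.

\begin{lem}\label{comp}
Let $(G,r)$ be either $(F,p)$ or $(F',p-1)$. If $M'\ge\max(2,M/4)$, then pointwise
\[
|P_{M'}G(u_{\le M})|\lesssim\Big(\sum_{K\le M}u_K^*\Big)^{r-1}\sum_{K\le M}\Big(\frac K{M'}\Big)^ru_K^*.
\]
\end{lem}

\begin{proof}
Fix $(t,x)$. Put $f(y):=u_{\le M}(t,x+y/M')$ and, for real $j\ge0$,
\[
a_j:=\sum_{K\le M}(K/M')^ju_K^*(t,x).
\]
Let $[\cdot]_j$ be the H\"older seminorm of order $j$ on the ball $|y|\le\varrho$. For integer $j$ this means the $L^\infty$ norm of the derivatives of order $j$. By \eqref{lc}, $[f]_j\lesssim\langle\varrho\rangle^{10}a_j$ for $0\le j\le3$. The function $F''$ is H\"older continuous of order $p-2$, and bounded if $p=2$. So the chain rule gives
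\begin{align*}
[F'(f)]_{p-1}&\lesssim\langle\varrho\rangle^{30}\big(a_1^{p-1}+a_0^{p-2}a_{p-1}\big),\\
[F(f)]_p&\lesssim\langle\varrho\rangle^{30}\big(a_1^p+a_0^{p-2}a_1a_{p-1}+a_0^{p-2}a_{p-2}a_2+a_0^{p-1}a_p\big).
\end{align*}
H\"older's inequality yields $a_j\le a_0^{1-j/r}a_r^{j/r}$ for $0\le j\le r$. In both cases we get $[G(f)]_r\lesssim\langle\varrho\rangle^{30}a_0^{r-1}a_r$. Thus $G(f(y))$ differs from a polynomial by $O(\langle y\rangle^{33}a_0^{r-1}a_r)$. The kernel of $P_{M'}$ is a Schwartz function at scale $1/M'$ whose moments all vanish, and the lemma follows.
\end{proof}

The second lemma balances this gain against the numbers $J_K$.

\begin{lem}\label{sum}
For $M\ge R$ and $K\le M$ we have
\begin{equation}\label{num}
\cE^{\frac{p-1}2}\Big(\frac KM\Big)^{p-1}\max(J_K,J_M)^{\frac{p-2}2}\le N^{-\delta}\min(M,N)\,J_M^{1/2}.
\end{equation}
If \eqref{H} holds, then
\begin{equation}\label{wsmall}
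\|(w^*)^{p-1}\|_2\lap N^{-\delta},
\end{equation}
and for $M\ge R$ and $I\subset[0,\tau]$ with $|I|\le T/J_M$,
\begin{equation}\label{key}
\sum_K\min\Big(1,\frac KM\Big)^p\|(v^*)^{p-2}u_K^*\|_{L^2(I\times\R^3)}\lap N^{-\delta}\cE^{-1/2}Mc_M.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{num} it suffices to treat real $K,M$ with $R\le K\le M\le N$. Indeed, the left side does not decrease if we replace $K<R$ by $R$, or $(K,M)$ with $M>N$ by $(\min(K,N),N)$. In this range the left side is a power of $K$, so we only need $K=R$ and $K=M$. Write $M=R\ell$ with $\ell\ge1$, so that $J_M=R\ell^{-\gamma}$. By \eqref{gap} the two cases reduce to
\[
\ell^{\gamma/2}\le\ell^p\qquad\text{and}\qquad\ell^{\gamma(3-p)/2}\le\ell.
\]
Both hold by the definition of $\gamma$.

For \eqref{wsmall} use \eqref{strK} with $\sigma=s_l$. Since $\frac2{1-s_l}=2(p-1)\le\frac2{s_l}$, we get
\[
\|w^*\|_{L^{2(p-1)}_{t,x}}\lap\sum_{K>N}K^{s_l}c_K\lesssim N^{s_l-s},
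\]
and $(p-1)(s-s_l)\ge\delta$.

For \eqref{key}, H\"older's inequality, \eqref{katoK} and \eqref{l2} give, with all norms taken on $I\times\R^3$,
\[
\|(v^*)^{p-2}u_K^*\|_{L^2}\le\|v^*u_K^*\|_{L^2}^{p-2}\|u_K^*\|_{L^2}^{3-p}\lap\cE^{\frac{p-2}2}c_K\max(J_K,J_M)^{\frac{p-2}2}J_M^{-1/2}.
\]
By \eqref{env} and \eqref{num}, each term of \eqref{key} with $K\le M$ is $\lap N^{-\delta}\cE^{-1/2}\min(M,N)c_M$. There are $O(\log M)$ such terms, and $\min(M,N)\log M\lesssim M\log N$. If $K>M$ then $J_K\le J_M$, and we use $\sum_{K>M}c_K\lesssim c_M$ together with \eqref{num} for $K=M$.
\end{proof}

We now prove Proposition \ref{lt} by applying \eqref{dual}. The first term there is $O(A^{1/2}c_M)$. This follows from the energy bound in \eqref{H} if $M\le N$, and from the definition of $c_M$ if $M>N$. The term $\mu u$ contributes $\lap c_M/M\le N^{-\delta}c_M$.

Write $F(u)=F(u_{\le M})+\big(F(u)-F(u_{\le M})\big)$. The test function $\psi$ only sees $(P_{M/2}+P_M+P_{2M})F(u_{\le M})$, to which Lemma \ref{comp} applies. The second part is $O((v^*+w^*)^{p-1}\sum_{K>M}u_K^*)$. Therefore
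\[
\Big|\int_I\int F(u)\overline\psi\Big|\lesssim\sum_K\min\Big(1,\frac KM\Big)^p\int_I\int\big((v^*)^{p-1}+(w^*)^{p-1}\big)u_K^*|\psi|.
\]
By the Cauchy-Schwarz inequality, \eqref{kato} and \eqref{key}, the contribution of $v^*$ is $\lap N^{-\delta}Mc_M$.

For the contribution of $w^*$ fix $\sigma:=\min(\frac14,\frac{s-\eta}2)$. We place $(w^*)^{p-1}$ in $L^2_{t,x}$, $u_K^*$ in $L_t^{2/\sigma}L_x^{2/(1-\sigma)}$ and $\psi$ in $L_t^{2/(1-\sigma)}L_x^{2/\sigma}$. Note that $J_K/J_M\le\max(1,M/K)^\gamma$. By \eqref{wsmall}, \eqref{strK} and \eqref{str3} this contribution is
\[
\lap N^{-\delta}M\sum_K\min\Big(1,\frac KM\Big)^{p-\gamma\sigma/2}\Big(\frac KM\Big)^\sigma c_K\lesssim N^{-\delta}Mc_M.
\]
In the last step we used \eqref{env}, $\gamma\sigma/2\le\frac34<p-1$ and $\sigma<s-\eta$. This proves Proposition \ref{lt}.

\section{Proof of ``Almost conservation of energy and flux''}\label{secacl}

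The function $v$ satisfies
\[
\partial_{tt}v-\Delta v+\mu v+F(v)=Q:=F(v)-P_{\le N}F(u).
\]
Let $\zeta\ge0$ be a Schwartz function on $\R$ with integral one, such that $\zeta\gtrsim1$ on $[-1,1]$ and $\widehat\zeta$ is supported in $[-1,1]$. Let $Z(r):=\int_{-\infty}^r\zeta$. Given $\theta$ and $c$, put $\omega:=x\cdot\theta-t+c$. We take either $\chi:=Z(N\omega)$ or $\chi:=1$, and we set $h:=\chi\,\partial_tv$. Multiplying the equation by $h$ gives, for $0\le t_1\le\tau$,
\begin{multline*}
\int\chi e(v)(t_1)\,dx+\int_0^{t_1}\!\!\int(-\partial_t\chi)\Big(\tfrac12|L_\theta v|^2+\tfrac12|\nabla_\theta^\perp v|^2+\tfrac1{p+1}|v|^{p+1}\Big)\,dx\,dt\\
\le E(v(0))+\int_0^{t_1}\!\!\int hQ\,dx\,dt.
\end{multline*}
The choice $\chi=1$ bounds the energy. For the other choice $-\partial_t\chi=N\zeta(N\omega)$, so we control the average of the flux over the planes $\Pi_{\theta,c'}$ with $|c'-c|\le1/N$. Since $v$ has frequencies $\lesssim N$, \eqref{lc} and Jensen's inequality bound the flux through one plane by the supremum of these averages. In view of \eqref{init} it remains to show that
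\begin{equation}\label{goal}
\Big|\int_0^{t_1}\!\!\int hQ\Big|\lap N^{-\delta}\cE.
\end{equation}

Let $\chi_0:=Z(N\omega/128)$, or $\chi_0:=1$ if $\chi=1$. We split $h=h_{lo}+h_{hi}$, where
\[
h_{lo}:=\chi_0\,\partial_tu_{\le N/128},\qquad h_{hi}=\chi\,\partial_t(v-u_{\le N/128})+(\chi-\chi_0)\,\partial_tu_{\le N/128}.
\]
Then $h_{lo}$ has frequencies $\le N/32$ and $h_{hi}$ has frequencies $\lesssim N$. With $h^*:=|h_{hi}|*\rho_N$ we have
\begin{equation}\label{hpt}
|h_{hi}|+|P_{\le N}h_{hi}|\lesssim h^*,\qquad|h_{lo}|+h^*\lesssim Nv^*.
\end{equation}
We claim that
\begin{equation}\label{hhi}
\|v^*h^*\|_2\lap\cE.
\end{equation}
It suffices to bound $\|v^*h_{hi}(\cdot+y)\|_2$ uniformly in $y$. The first part of $h_{hi}$ is $O(N\sum_{N/128<K\le N}u_K^*)$, and by \eqref{katoK} it contributes $\lap N\cE^{1/2}c_N=\cE$. In the second part we have $|\chi-\chi_0|\lesssim\langle N\omega\rangle^{-1}$. By Bernstein's inequality, $\partial_tu_{\le N/128}$ has squared $L^2_{x_\perp}$ norm $\lap N\cE$ for each fixed $t$ and $x\cdot\theta$. We integrate first over each null plane and then in $c$. This bounds the square of the second contribution by
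\[
N^{-1}\sup_c\|v^*\|^2_{L^2_tL^\infty_{x_\perp}(\Pi_{\theta,c})}\cdot N\cE\lap\cE^2,
\]
where we used \eqref{plane}. This proves \eqref{hhi}.

Since $Q=P_{>N}F(v)-P_{\le N}(F(u)-F(v))$, the integral in \eqref{goal} equals $X_1-X_2-X_3-X_4$, where
\begin{align*}
X_1&:=\iint h_{hi}\,P_{>N}F(v),&X_2&:=\iint(P_{\le N}h_{hi})\big(F(u)-F(v)\big),\\
X_3&:=\iint h_{lo}F'(v)w,&X_4&:=\iint h_{lo}\big(F(u)-F(v)-F'(v)w\big).
\end{align*}
We shall use that $\|v^*w^*\|_2\lap\cE^{1/2}c_N=\cE/N$, by \eqref{katoK}. With \eqref{wsmall} this gives
\begin{equation}\label{pure}
N\iint v^*(w^*)^p\le N\|v^*w^*\|_2\|(w^*)^{p-1}\|_2\lap N^{-\delta}\cE.
\end{equation}

\begin{itemize}
\item \emph{The terms $X_1$ and $X_2$.} By Lemma \ref{comp} and \eqref{hpt},
\[
|X_1|+|X_2|\lesssim\|v^*h^*\|_2\sum_K\min\Big(1,\frac KN\Big)^p\|(v^*)^{p-2}u_K^*\|_2+N\iint v^*(w^*)^p.
\]
This is $\lap N^{-\delta}\cE$ by \eqref{hhi}, \eqref{key} with $M=N$, and \eqref{pure}.

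\item \emph{The term $X_3$.} The product $h_{lo}w$ has frequencies $>N/2$, so $F'(v)$ can be replaced by $P_{>N/4}F'(v)$. For $K\le N$ we have $u_K^*\le v^*$, so Lemma \ref{comp} gives
\[
|P_{>N/4}F'(v)|\lesssim\sum_{K\le N}\Big(\frac KN\Big)^{p-1}(v^*)^{p-2}u_K^*\le v^*\sum_{K\le N}\Big(\frac KN\Big)^{p-1}(u_K^*)^{p-2}.
\]
By \eqref{strK} with $\sigma=1$ and H\"older's inequality in time,
\[
\|(u_K^*)^{p-2}\|_{L^2_tL^\infty_x}\lap(\cE J_K)^{\frac{p-2}2}.
\]
We place $h_{lo}$ in $L^\infty_tL^2_x$ and $v^*w^*$ in $L^2_{t,x}$. Using \eqref{num} with $M=N$, we get
\[
|X_3|\lap\cE^{1/2}\cdot\frac\cE N\sum_{K\le N}\Big(\frac KN\Big)^{p-1}(\cE J_K)^{\frac{p-2}2}\lap N^{-\delta}\cE.
\]

\item \emph{The term $X_4$.} Taylor's formula and \eqref{hpt} give
\[
|X_4|\lesssim N\|v^*w^*\|_2\|(v^*)^{p-2}w^*\|_2+N\iint v^*(w^*)^p.
\]
This is $\lap N^{-\delta}\cE$ by \eqref{key} with $M=N$ and \eqref{pure}.
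\end{itemize}

This proves \eqref{goal}, and with it Proposition \ref{acl}.

\section{Proof of Theorem \ref{two}}

Now $d=2$ and $p=3$. We keep the definitions of $v$, $w$, $\cE$, $\cF$, $x_K$, $c_K$ and of the majorants, and \eqref{init} still holds. Since $F$ is a polynomial, no subdivision of time is needed. We put
\[
\delta:=\tfrac23(s-\tfrac14),\qquad R:=N^{1-\delta},\qquad\tilde c_K:=c_K\max(1,N/K)^{4/\delta},
\]
so that $\cE^{2/3}=N^{1-2\delta}$. We write $x_K:=x_K([0,\tau])$ and replace \eqref{H} by
\begin{equation}\label{H2}
\cF(\tau)\le A\cE,\qquad x_K\le A\tilde c_K\quad(K>R).
\end{equation}
It is enough to prove Propositions \ref{lt} and \ref{acl} under \eqref{H2}, with $\tilde c_M$ in place of $c_M$ and $I=[0,\tau]$. The three steps of Section \ref{secmain} then apply unchanged.

\begin{itemize}
\item \emph{Frequencies just below $R$.} By \eqref{str2} and \eqref{trans},
\begin{equation}\label{w2}
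\|u_K^*\|_{L_t^{12}L_x^3}\lesssim K^{1/4}x_K,\qquad\|u_K^*\|_{L_t^8L_x^4}\lesssim K^{3/8}x_K.
\end{equation}
Hence $\|w^*\|_{L^{12}_tL^3_x}\lap N^{\frac14-s}$ and $\|u\|_{L^3_{t,x}}\lap\cE^{1/2}$. Duhamel's formula and the bound $\|P_K(u^3)\|_{L^2_x}\lesssim K\|u\|^3_{L^3_x}$ give $x_K\lap N^3\le N^4c_K\le\tilde c_K$ for $R/16\le K\le R$. Thus $x_K\lap\tilde c_K$ for all $K\ge R/16$.

\item \emph{Weighted bounds.} We claim that for free waves at frequency $M\ge R/16$,
\begin{equation}\label{kato2}
\|v^*\psi\|_2+\sup_{\theta,c}\|v^*\|_{L^2_tL^\infty_{x_\perp}(\Pi_{\theta,c})}\lap\kappa:=\cE^{1/3}.
\end{equation}
Again it suffices to treat the functions $g$ of Section \ref{secwb}. They still obey \eqref{split} and \eqref{fluxg}, and $\|\nabla g\|_{L^\infty_tL^2_x}\lap\cE^{1/2}$. We have $|g|\le\kappa+G$ with $G:=\max(|g|-\kappa,0)$, and the constant $\kappa$ is acceptable in \eqref{kato2}. By \eqref{split},
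\[
G\le\kappa^{-1}|k_1*v|^2+N^{-1}|k_2*L_\theta v|.
\]
The flux controls $v$ in $L^4(\Pi_{\theta,c})$, and $\kappa\le N$. Therefore
\[
\|G\|_{\Pi_\theta}\lap\kappa^{-1}\cE^{1/2},\qquad\|\nabla_\theta^\perp G\|_{\Pi_\theta}\lap\cE^{1/2}.
\]
The inequality $\|G\|_{L^\infty(\R)}^2\le2\|G\|_{L^2(\R)}\|G'\|_{L^2(\R)}$ and $\cE/\kappa=\kappa^2$ give the bound on the planes. By Proposition \ref{bil},
\[
\|(P_{\le M/16}G)\psi\|_2\lap\cE^{1/2}\sum_\lambda\lambda^{1/2}\min(\kappa^{-1},\lambda^{-1})\lesssim\kappa.
\]
By \eqref{str2} and $M\gtrsim\cE^{2/3}$,
\[
\|(P_{>M/16}G)\psi\|_2\lap M^{-1}\|\nabla G\|_{L_t^\infty L_x^2}\|\psi\|_{L^4_tL^\infty_x}\lap\cE^{1/2}M^{-1/4}\lesssim\kappa.
\]
This proves \eqref{kato2}. The transference argument of Section \ref{secwb} now yields
\begin{equation}\label{katoK2}
\|v^*u_K^*(\cdot+y)\|_2\lap\kappa\,\tilde c_K\qquad(K\ge R/16).
\end{equation}

\item \emph{Long-time bound.} Let $M>R$ and apply \eqref{dual}. The first term and the term $\mu u$ are treated as before. The function $u_{\le M/16}^3$ is orthogonal to $\psi$. By \eqref{kato2}, \eqref{katoK2}, \eqref{w2} and $\|\psi\|_{L^4_tL^\infty_x}\lesssim M^{3/4}$,
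\begin{align*}
\frac1M\Big|\iint u^3\overline\psi\Big|&\lesssim\frac1M\sum_{K>M/16}\iint\big((v^*)^2+(w^*)^2\big)u_K^*|\psi|\\
&\lap\sum_{K>M/16}\Big(\frac{\kappa^2}M+N^{2(\frac14-s)}\Big(\frac KM\Big)^{1/4}\Big)\tilde c_K\lesssim N^{-\delta}\tilde c_M.
\end{align*}
Here we used $\kappa^2/R=N^{-\delta}$ and $s-\eta>\frac14$.

\item \emph{Energy and flux.} The reduction of Section \ref{secacl} to $X_1,\dots,X_4$ is unchanged. The proof of \eqref{hhi} now gives $\|v^*h^*\|_2\lap\kappa\cE^{1/2}$. Let $b:=\sum_{K>N/16}u_K^*$, so that $w^*\le b$ and $\|v^*b\|_2\lap\kappa c_N$ by \eqref{katoK2}. Frequency supports allow us to replace $v^3$ by $v^3-u_{\le N/16}^3$ in $X_1$, and $v^2$ by $v^2-u_{\le N/16}^2$ in $X_3$. Hence
\[
\sum_{j=1}^4|X_j|\lesssim\|v^*h^*\|_2\|v^*b\|_2+N\|v^*b\|_2^2+N\iint v^*(w^*)^3.
\]
The first two terms are $\lap\kappa^2\cE/N=N^{-2\delta}\cE$. In the third we order the frequencies and use \eqref{katoK2} and \eqref{w2}. It is
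\[
\lap N\kappa\sum_{K_1\ge K_2\ge K_3>N}K_1^{-s}(K_2K_3)^{\frac38-s}\lesssim N\kappa N^{3(\frac14-s)}=N^{-\frac53(s-\frac14)}\cE.
\]
To sum, we bounded $(K_2K_3)^{1/8}$ by $K_1^{1/4}$. This proves \eqref{goal} and completes the proof of Theorem \ref{two}.
\end{itemize}

\section{Proof of ``Bilinear estimate''}\label{secbil}

Polar coordinates in frequency write $\psi$ as a superposition of plane waves:
\[
\psi(t,x)=\int_{S^{d-1}}\psi_\theta(x\cdot\theta-t)\,d\theta,\qquad
\psi_\theta(r):=(2\pi)^{-d}\int_0^\infty e^{i\varrho r}\widehat{\psi_0}(\varrho\theta)\varrho^{d-1}\,d\varrho.
\]
By Plancherel's theorem,
\begin{equation}\label{pl}
\int_{S^{d-1}}\|\psi_\theta\|^2_{L^2(\R)}\,d\theta\lesssim M^{d-1}.
\end{equation}
For each $\theta$ we decompose $g$ according to its frequency transverse to $\theta$:
\[
g\psi=\sum_\lambda\int_{S^{d-1}}G_{\lambda,\theta}\,d\theta,\qquad G_{\lambda,\theta}:=(P^\theta_\lambda g)\,\psi_\theta(x\cdot\theta-t).
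\]
The factor $\psi_\theta(x\cdot\theta-t)$ is constant on each plane $\Pi_{\theta,c}$. Therefore
\begin{equation}\label{one}
\|G_{\lambda,\theta}\|_2^2=\int_\R|\psi_\theta(-c)|^2\|P^\theta_\lambda g\|^2_{L^2(\Pi_{\theta,c})}\,dc\le\|\psi_\theta\|^2_{L^2(\R)}\|P_\lambda^\theta g\|^2_{\Pi_\theta}.
\end{equation}
The frequencies $\xi$ of $G_{\lambda,\theta}$ satisfy $\xi\cdot\theta\ge\frac M2-\frac M8$ and $|\xi-(\xi\cdot\theta)\theta|\le2\lambda$. So for a fixed $\xi$, the directions $\theta$ that contribute lie in a cap of measure $O((\lambda/M)^{d-1})$. Plancherel's theorem and the Cauchy-Schwarz inequality in $\theta$, followed by \eqref{one} and \eqref{pl}, give
\[
\Big\|\int_{S^{d-1}}G_{\lambda,\theta}\,d\theta\Big\|_2^2\lesssim\Big(\frac\lambda M\Big)^{d-1}\int_{S^{d-1}}\|G_{\lambda,\theta}\|_2^2\,d\theta\lesssim\lambda^{d-1}\sup_\theta\|P_\lambda^\theta g\|^2_{\Pi_\theta}.
\]
Taking square roots and summing in $\lambda$ proves Proposition \ref{bil}.

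\end{document}
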